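\documentclass{article}
\usepackage{amsmath, amssymb, amsthm, fullpage}
\usepackage{algorithm, algorithmic}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newcommand{\xset}{\mathcal{X}}
\newcommand{\zset}{\mathcal{Z}}
\newcommand{\Reals}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\otil}{\widetilde{\mathcal{O}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\hX}{\widehat{X}}
\newcommand{\hS}{\widehat{\Sigma}}
\newcommand{\Probe}{\textsc{Probe}}
\newcommand{\Sample}{\textsc{Sample}}
\newcommand{\Round}{\textsc{Round}}
\newcommand{\Descend}{\textsc{Descend}}
\DeclareMathOperator{\diam}{diam}
\renewcommand{\algorithmicrequire}{\textbf{input}}
\renewcommand{\algorithmicensure}{\textbf{output}}

\begin{document}

\begin{center}
{\LARGE\bf Stochastic convex bandits with $d^{17/12}\sqrt{T}$ regret}

\vspace*{.2in}
Claude. Autonomous unpublished manuscript
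\end{center}

\begin{abstract}
We study the minimization of a bounded convex function over a convex
body in $\Reals^d$ from noisy function values. The best known regret
after $T$ queries is $\otil(d^{3/2}\sqrt{T})$, and the best known lower
bound is $\Omega(d^{4/3}\sqrt{T})$. We give an algorithm with regret
$\otil(d^{17/12}\sqrt{T})$ for every domain and every horizon, so the
exponent $3/2$ is not optimal. The same algorithm finds a
$\gamma$-minimizer with $\otil(d^{11/4}/\gamma^2)$ queries, improving on
$\otil(d^3/\gamma^2)$. It uses the observation noise to drive a Langevin
diffusion, and runs an accelerated gradient method on the associated
free energy.
\end{abstract}

\section{Introduction}

In a stochastic convex bandit problem, a learner repeatedly picks a
point of a convex set, pays the value of an unknown convex function at
that point, and sees this value corrupted by noise. Agarwal, Foster,
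Hsu, Kakade and Rakhlin~\cite{AFHKR} showed that convexity alone is
enough for regret of order $\sqrt{T}$ times a polynomial in the
dimension. Their bound is $\otil(d^{16}\sqrt{T})$. Later work lowered
the exponent of $d$ to $3/2$~\cite{LG23,FHLM,Lbook,BJLR}, and Rajaraman
and Han~\cite{RH} showed that it cannot be less than $4/3$.

Is $3/2$ the right exponent? We show that it is not. Our main result,
Theorem~\ref{thm:main}, is an algorithm whose regret is
$\otil(d^{17/12}\sqrt{T})$ with high probability. There is no
lower-order term and no assumption on the shape of the domain. With
other parameters the algorithm finds a $\gamma$-minimizer using
$\otil(d^{11/4}/\gamma^2)$ queries. For Lipschitz functions on the unit
ball it also attains regret $\otil(dT^{3/5})$ when $T\ge d^{10/3}$. We do
not determine the minimax rate: a factor $d^{1/12}$ remains between our
regret bound and the lower bound.

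Section~\ref{sec:related} reviews earlier work and
Section~\ref{sec:outline} explains the method. Section~\ref{sec:sampler}
develops a sampler that uses only noisy function values. The full
algorithm is in Section~\ref{sec:alg}, and it is analyzed in
Section~\ref{sec:analysis}.

\paragraph{Notation and setup:} The domain $\xset\subset\Reals^d$ is
known, compact and convex. By passing to its affine hull and adding a
dummy coordinate if needed, we assume that it has nonempty interior and
that $d\ge2$. The unknown function $f\colon\xset\to\Reals$ is continuous
and convex, with $\max f-\min f\le1$. A query at $x\in\xset$ returns
$f(x)+\varepsilon$, where $\E e^{\lambda\varepsilon}\le e^{\lambda^2/2}$
for all $\lambda$, conditionally on the past and on $x$. The model
of~\cite{AFHKR}, with a $1$-Lipschitz function and $\sigma$-subgaussian
noise, reduces to this one on dividing by $\max\{\sigma,\diam\xset\}$.
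If $x^*$ minimizes $f$, the regret of the queries $x_1,\dots,x_T$ is
\[ R_T=\sum_{t=1}^T\bigl(f(x_t)-f(x^*)\bigr). \]
Our algorithm uses only differences of observations, so we take
$f(x^*)=0$. We write $K_a=\{x\in\xset: f(x)\le a\}$. The \emph{cost} of a
query is the conditional expectation of $f$ at the query point, given
the history before that point is drawn.

The letter $Z$ denotes a standard Gaussian vector, and $\|\cdot\|$ is
the Euclidean norm. A \emph{gauge} is a finite, nonnegative, convex and
positively homogeneous function on $\Reals^d$. It need not be symmetric.
A convex body $D$ with $0$ in its interior has the gauge
$\|v\|_D=\inf\{t>0:v\in tD\}$. The \emph{width} of a bounded set $D$ is
$w(D)=\E\sup_{x\in D}\ip{x}{Z}$.

\section{Related work}
\label{sec:related}

The method of Agarwal et al.~\cite{AFHKR} is a cutting-plane algorithm
built on a construction of Nemirovski and Yudin~\cite{NY}. They asked
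whether random walks could reduce the dependence on $d$. Belloni et
al.~\cite{BLNR} used simulated annealing to do so for the optimization
error. For regret, Lattimore and Gy\"orgy obtained the exponent $9/2$
with the ellipsoid method~\cite{LG21}, and then $3/2$ for unconstrained
problems with an online Newton method~\cite{LG23}. Fokkema et
al.~\cite{FHLM} extended the Newton method to constrained problems; see
also the monograph~\cite{Lbook}. Averaging the query points of these
methods gives a $\gamma$-minimizer after $\otil(d^3/\gamma^2)$ queries.

For adversarial losses, Flaxman et al.~\cite{FKM} obtained regret
$\mathcal{O}(\sqrt{d}\,T^{3/4})$ for Lipschitz functions on the unit
ball. Bubeck, Eldan and Lee~\cite{BEL} gave a polynomial-time algorithm
with regret $\otil(\mathrm{poly}(d)\sqrt{T})$ and conjectured the rate
$d^{3/2}\sqrt{T}$. Bakhtiari et al.~\cite{BJLR} recently attained that
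rate on every convex body. To our knowledge no smaller exponent was
known for stochastic losses. The usual information-ratio argument
provably cannot give one~\cite{BLS}.

The lower bound $\Omega(d\sqrt{T})$ holds already for linear
functions~\cite{DHK}. For Lipschitz functions on the unit ball,
Rajaraman and Han~\cite{RH} proved the lower bounds
$\Omega(\sqrt{d}\,T^{3/4})$ for $T$ between order $d^2$ and order
$d^{10/3}$, and $\Omega(d^{4/3}\sqrt{T})$ for larger $T$. They also
showed that $\Omega(d^{5/2}/\gamma^2)$ queries are needed to find a
$\gamma$-minimizer when $\gamma$ is small. On their family of functions
they match the regret bound by trading the cost of learning a hidden
subspace against the cost of searching inside it. Our algorithm makes an
analogous trade for arbitrary convex functions.

Several ingredients are borrowed. The one-point gradient estimate goes
back to~\cite{NY,FKM}, and the extension of $f$ beyond $\xset$ is that
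of~\cite{FHLM}, with a moving base point. Rounding by the covariance of
a Gibbs measure is standard in simulated annealing~\cite{LV}. The free
energy that we minimize is the local entropy of Chaudhari et
al.~\cite{Chaudhari}, who also estimate its gradient by Langevin
dynamics. Das et al.~\cite{DNR} absorb gradient noise into Langevin
noise through a central limit theorem. Our descent step combines Lan's
gradient sliding~\cite{Lan} with d'Aspremont's
observation~\cite{dAspremont} that acceleration tolerates gradient errors
that are uniformly small on the feasible set. We make gradients small by
Allen-Zhu's recursive regularization~\cite{AllenZhu}. The main geometric
input is the comparison of log-concave and Gaussian vectors due to Eldan
and Lehec~\cite{EL} and to Bizeul and Klartag~\cite{BK}.

\section{Outline of our approach}
\label{sec:outline}

Suppose that we know a point with $f\le\gamma$ and want one with
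$f\le0.8\gamma$. Learning the shape of $K_\gamma$ takes about
$d^3/\gamma^2$ queries, and this leads to regret $d^{3/2}\sqrt{T}$. We
learn the shape of a larger set $K_a$ instead. This takes about
$d^3/a^2$ queries, each of cost about $a$. It gives coordinates in which,
up to logarithmic factors, a standard Gaussian fits inside $K_a$ and
$w(K_a)\le d$.

To explore at cost $\gamma$ we shrink this Gaussian by the factor
$\gamma/a$. If $K_a$ had diameter $\sqrt{d}$, stochastic gradient descent
would now finish in about $n_0=d^2a^2/\gamma^4$ queries. But the diameter
can be as large as $d$, as it is for a simplex. The guarantee for
gradient descent then needs $dn_0$ queries, and nothing has been gained.

We reduce $dn_0$ to $\sqrt{d}\,n_0$ in three steps. First, about $n_0$
queries suffice to draw a sample from a localized Gibbs measure of $f$
at temperature $\gamma/d$, with a Euclidean error that does not grow with
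$d$. Second, such a sample estimates the gradient of a free energy $F$,
which is convex and $1$-smooth even though $f$ is not smooth. We must
minimize $F$ to accuracy about $d$ over distance $d$, and an accelerated
method does that in $\sqrt{d}$ steps. Third, each gradient error has
length about $\sqrt{d}$, but the width bound shows that it varies by only
about $d$ over $K_a$. The errors are therefore harmless if the iterates
stay in $K_a$. This set is unknown, so we use $f$ itself as a penalty,
and query it at the coarse level $a$.

The total cost is about
\[ \frac{d^3}{a}+\frac{d^{5/2}a^2}{\gamma^3}. \]
For $a=d^{1/6}\gamma$ this is $d^{17/6}/\gamma$, which corresponds to
regret $d^{17/12}\sqrt{T}$.

\paragraph{Conventions:} Fix a target accuracy $\gamma_*\in(0,1]$ and a
failure probability $\delta\in(0,1)$. Put
\[ L=C_0\log\frac{d}{\gamma_*\delta},\qquad M=dL^7,\qquad B=L^{10},\qquad
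P=L^{13}. \]
The universal constant $C_0$ is chosen last, so $L$ exceeds every other
universal constant in the proofs. We write $u\lesssim v$ if $u\le L^kv$
for a universal $k$. A quantity is \emph{moderate} if it is at most a
universal power of $dL/\gamma_*$, and hence at most $e^{L/10}$. All
scalar parameters below, their reciprocals and all iteration counts are
moderate. An event holds \emph{with high probability} (w.h.p.) if it
fails with probability at most a moderate multiple of $e^{-L}$. This is
preserved by a moderate number of intersections, and the failure
probability is then at most $\delta$.

We use four known facts. The first three are classical.
\begin{itemize}
\item[(F1)] Every gauge $N$ satisfies $N(v)\le\sqrt{2\pi}\,\|v\|\,\E N(Z)$,
by Jensen's inequality. By Gaussian concentration,
$\P\bigl(N(Z)>(1+t)\E N(Z)\bigr)\le e^{-t^2/4\pi}$ for $t>0$. Also
$\diam D\le\sqrt{2\pi}\,w(D)$.
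\item[(F2)] If $\psi$ is convex and $0\preceq\Sigma\preceq\Sigma'$, then
$\E\psi(\Sigma^{1/2}Z)\le\E\psi(\Sigma'^{1/2}Z)$.
\item[(F3)] Let $X$ have density proportional to $e^{-V}$, where $V$ is
smooth and $1$-strongly convex. Then $\mathrm{Cov}(X)\preceq I$, and
$\psi(X)-\E\psi(X)$ is $1$-subgaussian for every $1$-Lipschitz $\psi$.
Integration by parts gives $\E\ip{\nabla V(X)}{X-y}=d$ for every $y$, so
$\E V(X)\le\min V+d$.
\item[(F4)] Let $X$ have a log-concave density with mean $m$ and
covariance $\Sigma$. For every gauge $N$,
\[ L^{-1}\,\E N(\Sigma^{1/2}Z)\le\E N(X-m)\le L\,\E N(\Sigma^{1/2}Z). \]
If $X$ is uniform on a convex body $D$, then also
$w(\Sigma^{-1/2}D)\le L^2d$. Both statements hold with $C\log d$ in place
of $L$; see~\cite[Section~1.2]{BK}. The upper comparison is
from~\cite{EL}, the lower one is from~\cite{BK}, and the width bound is
due to E.~Milman~\cite{Milman}.
\end{itemize}

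\section{Sampling from noisy function values}
\label{sec:sampler}

\subsection{Algorithm description}

We first extend $f$ to $\Reals^d$. For $b$ in the interior of $\xset$, let
\begin{gather*}
p_b(x)=\max\{1,\,2\|x-b\|_{\xset-b}\},\qquad
q_b(x)=b+\frac{x-b}{p_b(x)}\in\xset,\\
f_b(x)=f(b)+p_b(x)\bigl(f(q_b(x))-f(b)\bigr)+2\bigl(p_b(x)-1\bigr).
\end{gather*}
A \emph{setting} is a triple $(b,s,\beta)$ with $\beta>0$, $0<s\le1$ and
$s\,\E\|Z\|_{\xset-b}\le1$. It defines
\[ \phi(x)=\beta\,\E f_b(x+sZ),\qquad V_c(x)=\phi(x)+\tfrac12\|x-c\|^2,
\qquad F(c)=-\log\E e^{-\phi(c+Z)}. \]
We call $\phi$ the \emph{potential} and $F$ the \emph{free energy}. Let
$\nu_c$ be the probability measure with density proportional to
$e^{-V_c}$, and let $m_c$ be its mean.

\begin{algorithm}[ht]
\caption{$\Probe(x)$ in the setting $(b,s,\beta)$}
\begin{algorithmic}[1]
\STATE Draw $Z$ and let $p:=p_b(x+sZ)$.
\STATE Query $f$ at $q_b(x+sZ)$ and at $b$, and call the answers $y$ and $y'$.
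\STATE Let $Y$ be $p(y-y')+2(p-1)$, clipped to $[-B,B]$.
\ENSURE $(Y,Z)$.
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[ht]
\caption{$\Sample(c)$ in the setting $(b,s,\beta)$, with accuracy $\eta\in(0,1]$}
\begin{algorithmic}[1]
\STATE Let $G:=\beta B/s$, $\alpha:=\eta^4/(G^2L^3)$,
$h:=\sqrt{\alpha(2-\alpha)}$ and $n:=\lceil L/\alpha\rceil$.
\STATE Let $x_0$ be the output of the previous call in this setting, or
$b$ if there is none.
\FOR{$k=0,\dots,n-1$}
\STATE Let $(Y_k,Z_k):=\Probe(x_k)$.
\STATE Draw a sign $\chi_k\in\{-1,1\}$ with mean $\alpha\beta Y_k/(hs)$.
\STATE Let $x_{k+1}:=x_k-\alpha(x_k-c)-h\chi_kZ_k$.
\ENDFOR
\ENSURE $x_n$.
\end{algorithmic}
\end{algorithm}

The vector $(\beta/s)YZ$ produced by $\Probe$ estimates $\nabla\phi(x)$.
The sampler replaces $Y$ by a slightly biased sign. The mean of this
sign is at most $\alpha G/h\le\sqrt{\alpha}\,G\le1/2$ in absolute value.
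The vector $\chi_kZ_k$ is almost a standard Gaussian, and its mean points
along the gradient. It therefore supplies both the noise and the drift
of a Langevin step.

\subsection{Analysis}

Suppose that $\Sample$ is called at adaptively chosen centers
$c_1=b,c_2,\dots$ and returns $\hX_1,\hX_2,\dots$. Call $i$ is
\emph{admissible} if $F(c_j)\le M$ for $1\le j\le i$ and
$\|c_j-c_{j-1}\|^2\le M$ for $2\le j\le i$.

\begin{theorem}[Guarantee for the sampler]
\label{thm:sampler}
Suppose that $\beta\ge d$ and $\phi(b)\le M$. Each call makes
$\lesssim\beta^2/(s^2\eta^4)$ queries. On an enlarged probability space
there are random vectors $X_i$ such that $X_i$ has law $\nu_{c_i}$ given
everything before call $i$. Moreover, w.h.p.\ every admissible call
satisfies:
\begin{enumerate}
\item[(a)] each of its queries has cost at most $5M/\beta$;
\item[(b)] $V_{c_i}(\hX_i)\le\min V_{c_i}+9M/L\le1.5M$;
\item[(c)] $\|\hX_i-X_i\|\le\eta$.
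\end{enumerate}
\end{theorem}

\subsubsection{The potential and the free energy}

\begin{lemma}[Properties of the extension]
\label{lem:ext}
\leavevmode
\begin{enumerate}
\item[(a)] The function $f_b$ is convex, equals $f$ where $p_b=1$, and
satisfies $f(q_b(x))+p_b(x)-1\le f_b(x)\le3p_b(x)$.
\item[(b)] For all $x$ and $v$, $f_b(x+v)\le f_b(x)+6\|v\|_{\xset-b}$.
\item[(c)] If $f(b)\le a\le1$ and $a>0$, then
$\|x-b\|_{K_{2a}-b}\le1+f_b(x)/a$ for all $x$.
\item[(d)] If $b$ is interior to $K_a$ and $s\,\E\|Z\|_{K_a-b}\le1/L$,
then for all $z\in\xset$,
\[ \E f_b\bigl(\tfrac34b+\tfrac14z+sZ\bigr)\le\tfrac34a+\tfrac14f(z)+e^{-L}. \]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $u(v)=f(b+v)-f(b)$. The function $g(v,t)=t\,u(v/t)+2(t-1)$ is
jointly convex on $\{t>0,\ t\ge\|v\|_{\xset-b}\}$. If
$t\ge2\|v\|_{\xset-b}$, then
\[ g(v,t)-g(v,t/2)=\tfrac t2\bigl(u(v/t)+[u(v/t)-u(2v/t)]+2\bigr)\ge0, \]
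so $g(v,\cdot)$ is nondecreasing on $[t,\infty)$. Hence
$f_b(b+v)-f(b)=\min\{g(v,t):t\ge p_b(b+v)\}$, which is convex in $v$. The
other claims follow from
$f_b=f\circ q_b+(p_b-1)(f\circ q_b-f(b)+2)$, where the last factor lies
in $[1,3]$.

(b) By convexity and (a),
$f_b(x+v)-f_b(x)\le\lim_{t\to\infty}f_b(x+tv)/t\le6\|v\|_{\xset-b}$.

(c) Let $t=1+f_b(x)/a$ and $x'=b+(x-b)/t$. Since $p_b(x)\le1+f_b(x)\le t$,
we have $p_b(x')=1$. Thus $f(x')=f_b(x')\le f(b)+f_b(x)/t\le2a$.

(d) The argument of $f_b$ equals $\frac12b+\frac14z+\frac14(b+4sZ)$. If
$b+4sZ\in K_a$, then $p_b=1$ at this point and the value is at most
$\frac34a+\frac14f(z)$. By (F1) the other case has probability
$e^{-\Omega(L^2)}$, and the value is always at most
$3+6s\|Z\|_{\xset-b}$. The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

It follows that $\phi$ is convex and that $\phi\ge\beta f_b\ge0$. By (b)
and (F1), $\|\nabla\phi\|\le16\beta/s\le G$. As a Gaussian smoothing of a
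Lipschitz function, $\phi$ has a Lipschitz gradient.

\begin{lemma}[One probe]
\label{lem:probe}
The two queries of $\Probe(x)$ have costs at most $\phi(x)/\beta$ and
$f(b)$. If $p_b(x)\le L^8$, then
$\|(\beta/s)\E[YZ]-\nabla\phi(x)\|\le e^{-L}$.
\end{lemma}

\begin{proof}
The costs follow from Lemma~\ref{lem:ext}(a). Let $Y_0$ be the value
before clipping. Then $\E[Y_0\mid Z]=f_b(x+sZ)-f(b)$, so
$(\beta/s)\E[Y_0Z]=\nabla\phi(x)$. If $\varepsilon,\varepsilon'$ are the
two noise terms, then
\[ |Y_0|\le p_b(x)\,\bigl(1+2s\|Z\|_{\xset-b}\bigr)\,
\bigl(3+|\varepsilon|+|\varepsilon'|\bigr). \]
The last two factors have subgaussian tails with universal constants,
and clipping occurs only if one of them exceeds $L$. Therefore
$\|\E[(Y-Y_0)Z]\|\le(\E(Y-Y_0)^2)^{1/2}\le e^{-\Omega(L^2)}$.
\end{proof}

\begin{lemma}[Properties of the free energy]
\label{lem:free}
Let $\beta\ge d$. Then $F\ge0$, $\nabla F(c)=c-m_c$,
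$0\preceq\nabla^2F\preceq I$ and $\|\nabla F\|^2\le2F$. Also
\[ 0.99\min V_c-3d\le F(c)\le\min V_c+dL. \]
\end{lemma}

\begin{proof}
We have $F\ge0$ because $\phi\ge0$. Differentiation gives
$\nabla F(c)=c-m_c$ and $\nabla^2F(c)=I-\mathrm{Cov}(\nu_c)$, and (F3)
bounds the Hessian. Then
$0\le F(c-\nabla F(c))\le F(c)-\frac12\|\nabla F(c)\|^2$. For the lower
bound on $F$, integrate
$e^{-V_c(x)}\le e^{-0.99\min V_c}e^{-\|x-c\|^2/200}$. For the upper bound,
apply the Gibbs variational principle to $\mathcal N(x,r^2I)$ with
$r=s/\beta$. By Lemma~\ref{lem:ext}(b), for every $x$,
\[ F(c)\le\E\phi(x+rZ)+\tfrac12\|x-c\|^2+d\log(1/r)
\le V_c(x)+6+d\log(\beta/s).\qedhere \]
\end{proof}

\subsubsection{Making the noise Gaussian}

The bound in the next lemma does not depend on $d$. This is why the
sampler can reach a dimension-free error.

\begin{lemma}[Biased signs]
\label{lem:sign}
Let $\chi\in\{-1,1\}$ satisfy $|\E[\chi\mid Z]|\le u\le1/2$. Then $\chi Z$
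can be coupled with a standard Gaussian vector $Z'$ so that
$\|\chi Z-Z'\|\le4u$ almost surely.
\end{lemma}

\begin{proof}
Let $g(z)=\E[\chi\mid Z=z]$. The density of $\chi Z$ relative to the law
of $Z$ is $1+\frac12(g(z)-g(-z))\in[1-u,1+u]$. Let $\Phi$ be the standard
normal distribution function. Take a closed set $D$, write
$\P(Z\in D)=\Phi(t)$, and put $\rho=\min\{\Phi(t),1-\Phi(t)\}$. Then
$\P(\chi Z\in D)\le\Phi(t)+u\rho$.

We claim that $\Phi(t)+u\rho\le\Phi(t+4u)$. If not, then
$\min\{\Phi,1-\Phi\}\ge\rho/2$ on $[t,t+4u]$. Since
$\Phi'\ge\frac12\min\{\Phi,1-\Phi\}$, integrating over this interval gives
a contradiction. By the Gaussian isoperimetric inequality, we conclude
that $\P(\chi Z\in D)\le\P(\mathrm{dist}(Z,D)\le4u)$ for every closed $D$.
By Strassen's theorem~\cite{Strassen}, this condition implies that the
coupling exists.
\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:sampler}}

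A call makes $2n\lesssim\beta^2/(s^2\eta^4)$ queries. Consider a call at a
center $c$ with $F(c)\le M$, and suppose that $V_c(x_0)\le4M$. This holds
for the first call. Once (b) is proved it also holds for the next
admissible call, because $V_{c'}(x)\le2V_c(x)+\|c-c'\|^2$.

\paragraph{Parts (a) and (b).} Let $S$ be the first $k$ with
$V_c(x_k)>5M$, or $n$ if there is none. For $k<S$ we have
$p_b(x_k)\le1+5M/\beta\le L^8$ and $\|x_k-c\|\le\sqrt{10M}\le G-1$. By
Lemma~\ref{lem:probe}, the conditional mean of $(h/\alpha)\chi_kZ_k$ is
within $e^{-L}$ of $\nabla\phi(x_k)$. So the chain is stochastic gradient
descent on $V_c$ with step $\alpha$. Its gradient noise is
$\mathcal{O}(\alpha^{-1/2})$-subgaussian in every direction. Moreover
$G\le\alpha^{-1/2}$, and w.h.p.\ $\|Z_k\|^2\le3dL$.

Lemma~\ref{lem:sgd} in the appendix therefore applies with
$J=L\sqrt{d/\alpha}$, and its error term is $dL^5$. Taking $y=x_0$ gives
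$V_c(x_k)\le4M+dL^5<5M$ for all $k\le S$. Hence $S=n$, and (a) follows
from Lemma~\ref{lem:probe} and $f(b)\le\phi(b)/\beta$. Now let $y$ be the
minimizer of $V_c$. Strong convexity gives $\|x_0-y\|^2\le8M$, so
$V_c(x_n)\le\min V_c+8M/L+dL^5$. Lemma~\ref{lem:free} gives
$\min V_c\le1.1M$, and (b) follows.

\paragraph{Part (c).} Define $t_0$ by $e^{-t_0}=1-\alpha$, so that
$h^2=1-e^{-2t_0}$. At step $k$, apply Lemma~\ref{lem:sign} conditionally
on the past. It gives a standard Gaussian $Z'_k$, independent of the
past, with $h\|\chi_kZ_k-Z'_k\|\le4\alpha G$. Since $Y_k$ is clipped, this
is possible at every step. Then draw the increments of a Brownian motion
$W$ on $[kt_0,(k+1)t_0]$, conditioned on
\[ \sqrt2\int_0^{t_0}e^{r-t_0}\,dW_{kt_0+r}=-hZ'_k. \]
Both sides have law $\mathcal N(0,h^2I)$, so $W$ is a standard Brownian
motion. Let $U$ solve $dU_t=-\nabla V_c(U_t)\,dt+\sqrt2\,dW_t$ with
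$U_0=x_0$. The difference $\Delta_k=x_k-U_{kt_0}$ satisfies
\[ \Delta_{k+1}=(1-\alpha)\Delta_k+D_k,\qquad
D_k=-h(\chi_kZ_k-Z'_k)+\int_0^{t_0}e^{r-t_0}\nabla\phi(U_{kt_0+r})\,dr. \]
The weights $e^{r-t_0}$ integrate to $\alpha$, so $\|D_k\|\le5\alpha G$.

Condition on the past at a step $k<S$ with $\|\Delta_k\|\le1$. Write
$u=U_{kt_0}$ and $A_r=U_{kt_0+r}-u$. Two uses of convexity give
\begin{equation}
\ip{\Delta_k}{\nabla\phi(u+A_r)-\nabla\phi(x_k)}
\le[\phi(x_k+A_r)-\phi(x_k)]-[\phi(u+A_r)-\phi(u)].
\label{eq:twoconvex}
\end{equation}
Since $\|u-c\|\le G$, the vector $A_r$ is a centered Gaussian with
covariance at most $h^2I$, plus a vector of length at most $2\alpha G$.
By Lemma~\ref{lem:ext}(b), for every $x$,
\[ \E\phi(x+hZ)-\phi(x)
=\beta\,\E\bigl[f_b(x+\sqrt{s^2+h^2}\,Z)-f_b(x+sZ)\bigr]
\le\frac{3\beta h^2}{s^2}\le\alpha G^2. \]
As $\phi$ is $G$-Lipschitz, the first bracket in~\eqref{eq:twoconvex}
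has mean at most $3\alpha G^2$. By Jensen's inequality, the second has
mean at least $-2\alpha G^2$. Integrating over $r$ and adding the bias
from Lemma~\ref{lem:probe}, we obtain
$\E\ip{\Delta_k}{D_k}\le5\alpha^2G^2+\alpha e^{-L}\le6\alpha^2G^2$.

Thus, as long as $k<S$ and $\|\Delta_k\|\le1$, each step increases
$\|\Delta_k\|^2$ by at most $37\alpha^2G^2$ plus a martingale difference
bounded by $20\alpha G$. By Azuma's inequality, w.h.p.\ the total increase
never exceeds
\[ 37n\alpha^2G^2+20\alpha G\sqrt{2nL}\le\frac{74\eta^4}{L^2}
+\frac{40\eta^2}{\sqrt L}\le\frac{\eta^2}{4}. \]
So w.h.p.\ $\|\Delta_n\|\le\eta/2$.

Finally, let $U'$ solve the same equation with the same $W$, starting
from an independent point $U'_0$ with law $\nu_c$. This law is
stationary, so $X=U'_{nt_0}$ has law $\nu_c$. Strong convexity gives
$\|U_{nt_0}-X\|\le e^{-nt_0}\|x_0-U'_0\|\le e^{-L}\|x_0-U'_0\|$. The last
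norm is w.h.p.\ moderate, by (F3) and $\|c-m_c\|^2\le2M$. Hence w.h.p.\
$\|x_n-X\|\le\eta$. \qed

\section{Algorithm for regret minimization}
\label{sec:alg}

Let $\mu$ be an interior point of $K_a$ and let $H$ be an invertible
matrix. We call $(\mu,H)$ a \emph{frame at level $a$} if
\begin{equation}
\E\|HZ\|_{K_a-\mu}\le P\qquad\text{and}\qquad w(H^{-1}K_a)\le d.
\label{eq:frame}
\end{equation}
The first condition says that we can explore in these coordinates. The
second says that the resulting estimates are accurate on all of $K_a$. A
frame is \emph{strict} if the first condition holds with $P/4$.

If $\mu$ and $\Sigma$ are the mean and covariance of the uniform
distribution on $\xset$, then (F4) shows that $(\mu,L^2\Sigma^{1/2})$ is a
strict frame at every level $a\ge1$. Algorithm~\ref{alg:main} starts from
this frame. In each epoch it updates the frame and then improves its
current point $\bar x$.

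\begin{algorithm}[ht]
\caption{Stochastic convex bandit algorithm with two levels}
\label{alg:main}
\begin{algorithmic}[1]
\REQUIRE target accuracy $\gamma_*$ and levels $a_0\ge a_1\ge\cdots$.
\STATE Let $(\mu,H)$ be the initial frame, $\bar x:=\mu$ and
$\gamma_\tau:=0.8^\tau$.
\FOR{epoch $\tau=0,1,\dots$ as long as $\gamma_\tau>\gamma_*$}
\STATE If $a_\tau<1$, let
$(\mu,H):=\Round(\mu,H,\min\{1,a_{\tau-1}\},\bar x)$.
\STATE Let $\bar x:=\Descend(\mu,H,a_\tau,\bar x,\gamma_\tau,3d)$.
\ENDFOR
\STATE Query $\bar x$ in all remaining rounds.
\end{algorithmic}
\end{algorithm}

Both subroutines first apply the change of variables $x\mapsto H^{-1}x$,
and undo it on their output. We describe and analyze them with $H=I$.
Both use the \emph{coarse setting} $(\mu,s_0,d/a)$, where $s_0=1/(PL)$. We
denote its potential by $\phi_0$.

\paragraph{\Round:} This step finds a center $c$ that is close to the
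mean of $\nu_c$, by making $\nabla F(c)$ small. It then builds the new
frame from the covariance of $\nu_c$.

\begin{algorithm}[ht]
\caption{$\Round(\mu,H,a,\bar x)$}
\begin{algorithmic}[1]
\STATE Use $\Sample$ in the coarse setting with $\eta:=1/(PL^5)$. Let
$c:=\mu$ and $n:=\lceil2L^2M/\eta^2\rceil$.
\FOR{phase $j=0,\dots,\lceil\log_2(d/\eta^2)\rceil$}
\STATE Let $o_j:=c$, $\lambda_j:=2^j\eta^2/d$ and $\alpha_j:=2^{-j}d/M$.
\STATE Repeat $n$ times:
$c:=c-\alpha_j\bigl(c-\Sample(c)+\lambda_j(c-o_j)\bigr)$.
\ENDFOR
\STATE Call $\Sample(c)$ another $n':=\lceil dL^2P^4\rceil$ times,
obtaining $\hX_1,\dots,\hX_{n'}$.
\STATE Let $\hS:=\frac1{n'}\sum_i(\hX_i-c)(\hX_i-c)^{\mathsf T}+9P^{-2}I$
and $\mu_1:=\mu+(c-\mu)/L^8$.
\ENSURE $\mu':=\frac78\bar x+\frac18\mu_1$ and $H':=L^3\hS^{1/2}$.
\end{algorithmic}
\end{algorithm}

\paragraph{\Descend:} This step runs an accelerated method on the free
energy of a \emph{fine setting}. Each outer iteration uses one sample.
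The inner loop approximately solves a proximal problem with the penalty
\[ \Psi(z)=\kappa\,\phi_0\bigl(\tfrac34\mu+\tfrac14z\bigr),\qquad
\kappa=5L^2, \]
and it uses only coarse probes. We write $\Pi_\zset$ for the Euclidean
projection onto $\zset$.

\begin{algorithm}[ht]
\caption{$\Descend(\mu,H,a,\bar x,\gamma,R)$}
\begin{algorithmic}[1]
\STATE Let $t:=\gamma/(100a)$ and $b:=(1-t)\bar x+t\mu$. Use $\Sample$ in
the fine setting $(b,\,ts_0,\,M/(5\gamma))$ with $\eta:=1$.
\STATE Let $\theta:=\sqrt d/R$, $m:=\lceil10/\theta\rceil$,
$G_0:=\kappa dB/(as_0)$, $n:=\lceil G_0^2L^2/\theta\rceil$ and
$\alpha:=(1-2^{-1/n})/\theta$.
\STATE Let $\omega_k:=2\alpha\theta(1-\alpha\theta)^{n-1-k}$,
$\zset:=\{z\in\xset:\|z-b\|\le R\}$ and $y_0:=z_0:=b$.
\FOR{$i=1,\dots,m$}
\STATE Let $c_i:=(1-\theta)y_{i-1}+\theta z_{i-1}$,
$g_i:=c_i-\Sample(c_i)$ and $u_0:=z_{i-1}$.
\FOR{$k=0,\dots,n-1$}
\STATE Let $(Y,Z):=\Probe(\frac34\mu+\frac14u_k)$ in the coarse setting.
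\STATE Let $v_k:=g_i+\theta(u_k-u_0)+\frac{\kappa d}{4as_0}YZ$ and
$u_{k+1}:=\Pi_\zset(u_k-\alpha v_k)$.
\ENDFOR
\STATE Let $z_i:=u_n$, $\bar z_i:=\sum_{k<n}\omega_ku_k$ and
$y_i:=(1-\theta)y_{i-1}+\theta\bar z_i$.
\ENDFOR
\ENSURE $q_b(\Sample(y_m))$.
\end{algorithmic}
\end{algorithm}

Apart from linear algebra, the algorithm needs the initial frame, the
gauges of $\xset$, and projections onto $\zset$. All of these concern
known convex sets.

\section{Analysis}
\label{sec:analysis}

We first record three consequences of having a frame $(\mu,I)$ at level
$a$. Convexity gives $K_{2a}\subseteq x^*+2(K_a-x^*)$, so by (F1),
\begin{equation}
\diam K_a\le3d,\qquad\diam K_{2a}\le6d,\qquad w(K_{2a})\le2d.
\label{eq:size}
\end{equation}
Parts (d) and (c) of Lemma~\ref{lem:ext} give
\begin{align}
\phi_0\bigl(\tfrac34\mu+\tfrac14z\bigr)&\le2d&&\text{for }z\in K_a,
\label{eq:upper}\\
\|x-\mu\|_{K_{2a}-\mu}&\le1+\phi_0(x)/d&&\text{if }a\le1\text{ or }x\in\xset.
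\label{eq:lower}
\end{align}
When $a>1$ and $x\in\xset$, the last inequality holds because
$K_{2a}=\xset$.

\subsection{Correctness of the frames}

We show that $\Round$ finds a suitable center, and then that the
covariance at such a center gives a frame. In this subsection $F$, $V_c$
and $\nu_c$ refer to the coarse setting, and $(\mu,I)$ is a frame at a
level $a\le1$. By~\eqref{eq:upper} we have $\phi_0(\mu)\le2d$, so
Theorem~\ref{thm:sampler} applies, and $F(\mu)\le2dL$ by
Lemma~\ref{lem:free}.

\begin{lemma}[Finding the center]
\label{lem:center}
W.h.p.\ all calls to $\Sample$ made by $\Round$ are admissible, and the
final center satisfies $\|c-m_c\|\le1/P$.
\end{lemma}

\begin{proof}
Phase $j$ is stochastic gradient descent on
$F_j(c)=F(c)+\frac12\lambda_j\|c-o_j\|^2$. Since $\lambda_j<2$, this
function is $3$-smooth. It is also nonnegative, so
$\|\nabla F_j\|^2\le6F_j$. Stop when $F_j$ first exceeds $M$. By
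Theorem~\ref{thm:sampler}, the gradient error in an admissible call is
$m_c-X$ plus a vector of length at most $\eta$. By (F3), $m_c-X$ is
$1$-subgaussian in every direction, and w.h.p.\ its length is at most
$\sqrt d+\sqrt{2L}$.

Put $J^2=3L^2M$, so that $\eta\le J/\sqrt n$. By induction, each gradient
estimate before the stopping time has length at most $J$, each step has
squared length at most $\alpha_j^2J^2\le M$, and the calls remain
admissible. The true gradient after such a step has length at most
$\sqrt{6M}+3\alpha_jJ\le J$. So Lemma~\ref{lem:sgd} applies, with error
term $3\cdot2^{-j}dL^5$. Taking $y=o_j$ shows that
$F_j\le F(o_j)+3\cdot2^{-j}dL^5$ throughout phase $j$. Summing over the
phases, this is at most $2dL+6dL^5<M$. Hence we never stop, and all calls
are admissible.

Let $p_j$ minimize $F_j$, let $o_{j+1}$ be the last point of phase $j$,
and put $\ell_j=\|\nabla F(p_j)\|=\lambda_j\|o_j-p_j\|$. Apply
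Lemma~\ref{lem:sgd} with $y=p_j$. Since $F_j$ is $\lambda_j$-strongly
convex and $\alpha_j\lambda_jn\ge2L^2$,
\begin{equation}
\lambda_j\|o_{j+1}-p_j\|
\le\Bigl(\frac{2\ell_j^2}{\alpha_j\lambda_jn}+6\eta^2L^5\Bigr)^{1/2}
\le\frac{\ell_j}{L}+\eta L^3.
\label{eq:phase}
\end{equation}
Consider the Moreau envelope
$o\mapsto\min_p\{F(p)+\frac12\lambda_{j+1}\|p-o\|^2\}$. Its gradient is
$\lambda_{j+1}$-Lipschitz, is nowhere longer than $\nabla F$, and has
length $\ell_{j+1}$ at $o_{j+1}$. Comparing with its value at $p_j$ gives
\[ \ell_{j+1}\le\ell_j+\lambda_{j+1}\|o_{j+1}-p_j\|
\le(1+2/L)\ell_j+2\eta L^3. \]
Also $\ell_0^2\le2\lambda_0F(\mu)\le4\eta^2L$, and there are at most $L$
phases. Thus $\ell_j=\mathcal{O}(\eta L^4)$ for all $j$. In the last phase
$\lambda_j\ge1$, so~\eqref{eq:phase} and the smoothness of $F$ give
$\|c-m_c\|=\|\nabla F(c)\|\le\eta L^5=1/P$.
\end{proof}

\begin{lemma}[Updating the frame]
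\label{lem:round}
Suppose also that $f(\bar x)\le a/4$. W.h.p.\ $\Round$ returns a strict
frame at every level in $[a/2,a]$, using $\lesssim d^3/a^2$ queries of
total cost $\lesssim d^3/a$.
\end{lemma}

\begin{proof}
There are $\lesssim d$ calls. By Theorem~\ref{thm:sampler} and
Lemma~\ref{lem:center}, each makes $\lesssim d^2/a^2$ queries of cost
$\lesssim a$.

Let $X$ have law $\nu_c$ at the final center, with mean $m$ and
covariance $\Sigma$. The exact samples attached to the last $n'$ calls
are independent copies of $X$. By (F3) and the standard bound for
subgaussian vectors~\cite{Vershynin}, w.h.p.\
\[ \Bigl\|\frac1{n'}\sum_i(X_i-m)(X_i-m)^{\mathsf T}-\Sigma\Bigr\|_{\rm op}
=\mathcal{O}\Bigl(\sqrt{(d+L)/n'}\Bigr)\le P^{-2}. \]
Moreover $\|(\hX_i-c)-(X_i-m)\|\le2/P$. So for each unit vector $v$, the
root mean square of the numbers $\ip{\hX_i-c}{v}$ is within $3/P$ of
$\ip{v}{\Sigma v}^{1/2}$. Therefore
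\begin{equation}
\tfrac12\Sigma\preceq\hS\preceq2\Sigma+27P^{-2}I.
\label{eq:cov}
\end{equation}

We now check the first condition in~\eqref{eq:frame}. Let
$D=K_{2a}-\mu$ and $D_1=K_{2a}-\mu_1$. By (F3) and Lemma~\ref{lem:free},
$\E\phi_0(X)\le2M$, so~\eqref{eq:lower} gives
$\E\|X-\mu\|_D\le1+2L^7$. By (F1), $\|c-m\|_D\le3$. With Jensen's
inequality these imply
\begin{equation}
\|c-\mu\|_D\le L^8/2.
\label{eq:cnear}
\end{equation}
Hence $\|\mu_1-\mu\|_D\le1/2$, and so $\|\cdot\|_{D_1}\le2\|\cdot\|_D$.
Since $\mu\in K_{2a}$, we also have
$\|\mu-c\|_{D_1}=L^8\|\mu-\mu_1\|_{D_1}\le L^8$. Thus
\[ \E\|X-m\|_{D_1}\le2\E\|X-\mu\|_D+\|\mu-c\|_{D_1}+2\|c-m\|_D\le2L^8. \]
By (F4), $\E\|\Sigma^{1/2}Z\|_{D_1}\le2L^9$. As $\E\|Z\|_{D_1}\le2P$, it
follows from~\eqref{eq:cov} and (F2) that
$\E\|\hS^{1/2}Z\|_{D_1}\le3L^9$. Finally,
$\mu'+\frac18D_1=\frac78\bar x+\frac18K_{2a}\subseteq K_{a/2}$. So
$\E\|H'Z\|_{K_{a/2}-\mu'}\le24L^{12}\le P/4$.

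For the second condition, let $K'=\frac34\mu+\frac14K_a$ and consider the
gauge $N(v)=\sup_{x\in K'}\ip{v}{x-\mu}$. For $x\in K'$, convexity
and~\eqref{eq:upper} give $\ip{\nabla\phi_0(X)}{x-X}\le\phi_0(x)\le2d$.
Also $\ip{X-c}{x-X}\le\ip{X-c}{x-c}$. Hence
\[ \ip{\nabla V_c(X)}{x-\mu}\le\ip{\nabla V_c(X)}{X-\mu}+2d
+\ip{X-m}{x-c}+\ip{m-c}{x-c}. \]
Take the supremum over $x\in K'$ and then the expectation. The first term
contributes $d$, by (F3). The third contributes
$\E N(X-m)\le Lw(K')\le Ld/4$, by (F4), (F2) and $\Sigma\preceq I$.
By~\eqref{eq:size} and~\eqref{eq:cnear} we have $\|x-c\|\le4dL^8$, so the
last term is at most $4dL^8/P\le d$. Altogether
$\E N(\nabla V_c(X))\le Ld$. Lemma~\ref{lem:dual} in the appendix now gives
$w(\Sigma^{-1/2}K')=\E N(\Sigma^{-1/2}Z)\le4L^2d$. By~\eqref{eq:cov} and
(F2), $w(H'^{-1}K_a)\le16\sqrt2\,d/L\le d$.

We have proved the first condition at level $a/2$ and the second at level
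$a$. Both then hold at every level in between.
\end{proof}

\subsection{Regret analysis}

\begin{theorem}
\label{thm:main}
There is a universal constant $C$ such that each of the following holds
with probability at least $1-\delta$.
\begin{enumerate}
\item[(a)] With $a_\tau=4d^{1/6}\gamma_\tau$ and
$\gamma_*=\min\{1,d^{17/12}/\sqrt T\}$, Algorithm~\ref{alg:main} has regret
\[ R_T\le C\,d^{17/12}\sqrt T\,\log^C(dT/\delta). \]
\item[(b)] With $a_\tau=4d^{1/8}\gamma_\tau$ and any $\gamma_*\in(0,1]$, it
finds a point with $f(\bar x)-f(x^*)\le\gamma_*$ after at most
$Cd^{11/4}\gamma_*^{-2}\log^C(d/(\gamma_*\delta))$ queries.
\item[(c)] If $\xset$ is the unit ball, $f$ is any $1$-Lipschitz convex
function and $T\ge d^{10/3}$, then a variant of the algorithm has regret
$R_T\le C\,dT^{3/5}\log^C(dT/\delta)$.
\end{enumerate}
\end{theorem}

\paragraph{Remarks:} In the model of~\cite{AFHKR}, the bound in (a) is
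multiplied by $\max\{\sigma,\diam\xset\}$. Part (c) improves on (a) when
$T<d^{25/6}$. It also shows that, up to logarithmic factors, the rate
$\sqrt d\,T^{3/4}$ stops being optimal exactly at $T=d^{10/3}$, where the
matching lower bound of~\cite{RH} ends. The usual doubling of the horizon
removes the need to know $T$.

We bound the cost of one call to $\Descend$ and then sum over the epochs.

\subsubsection{Bounding the cost of one descent step}

\begin{lemma}[One descent step]
\label{lem:descend}
Let $(\mu,H)$ be a frame at level $a$. Suppose that
$f(\bar x)\le\gamma\le1$, that $4\gamma\le a\le4d$, and that
$\max\{\sqrt d,\diam(H^{-1}K_a)\}\le R\le3d$. W.h.p.\ $\Descend$ returns a
point with $f\le0.8\gamma$, and its number of queries and total cost are
respectively
\[ \lesssim\frac{d^3}{a^2}+\frac{Rd^{3/2}a^2}{\gamma^4}
\qquad\text{and}\qquad
\lesssim\frac{d^3}{a}+\frac{Rd^{3/2}a^2}{\gamma^3}. \]
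\end{lemma}

\begin{proof}
Here $\phi$, $F$ and $\beta$ refer to the fine setting. Put
$M_0=\beta\gamma=M/5$ and $x^\circ=\frac34b+\frac14x^*$. By convexity,
$b+t(K_a-\mu)\subseteq K_{1.01\gamma}$. Hence
$ts_0\E\|Z\|_{K_{1.01\gamma}-b}\le1/L$, and the fine setting is a valid
setting. Lemma~\ref{lem:ext}(d) and Lemma~\ref{lem:free} give
\begin{equation}
\phi(b)\le1.02M_0,\qquad F(b)\le1.03M_0,\qquad F(x^\circ)\le0.77M_0.
\label{eq:start}
\end{equation}
Both $b$ and $x^\circ$ lie in $K_a$. So $x^\circ\in\zset$, and
$\Psi(x^\circ)\le2\kappa d$ by~\eqref{eq:upper}.

Since $(1-\alpha\theta)^n=1/2$, the weights $\omega_k$ sum to $1$ and lie
in $[1/(2n),2/n]$. Thus all iterates lie in $\zset$, whose diameter is at
most $2R=2\sqrt d/\theta$. Write $r_i=\|z_i-x^\circ\|$, and let
$\bar\Psi_i=\sum_k\omega_k\Psi(u_k)\ge\Psi(\bar z_i)$ be the average
penalty in iteration $i$. We analyze iteration $i$ assuming that its call
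to $\Sample$ is admissible, and then verify this by induction.

\medskip\noindent\emph{The inner loop.} This loop is projected stochastic
gradient descent on the $\theta$-strongly convex function
$\psi(u)=\ip{g_i}{u}+\Psi(u)+\frac\theta2\|u-z_{i-1}\|^2$. With
$\xi_k=v_k-\nabla\psi(u_k)$, we have
\[ \|u_{k+1}-x^\circ\|^2\le(1-\alpha\theta)\|u_k-x^\circ\|^2
-2\alpha\bigl(\psi(u_k)-\psi(x^\circ)+\ip{\xi_k}{u_k-x^\circ}\bigr)
+\alpha^2\|v_k\|^2. \]
Unrolling this recursion gives
\[ \sum_k\omega_k\bigl(\psi(u_k)-\psi(x^\circ)\bigr)
\le\tfrac\theta2r_{i-1}^2-\theta r_i^2
+\sum_k\omega_k\bigl(\tfrac\alpha2\|v_k\|^2-\ip{\xi_k}{u_k-x^\circ}\bigr). \]
Theorem~\ref{thm:sampler}(b) gives $\|g_i\|^2\le3M$, and $a\le4d$ gives
$G_0\ge L^{26}$. So w.h.p.\ $\|v_k\|^2\le G_0^2dL$. Since
$\alpha\le1/(\theta n)$, we get $\alpha\|v_k\|^2\le d/L$. The probed points
have $p_\mu=1$, so by Lemma~\ref{lem:probe} the conditional mean of $\xi_k$
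has length at most $\kappa e^{-L}$. Its centered part is
$\mathcal{O}(G_0)$-subgaussian in every direction. Hence w.h.p.\ the
weighted sum of inner products is
$\mathcal{O}(G_0R\sqrt{L/n}+\kappa Re^{-L})\le d/2$ in absolute value. By
Jensen's inequality,
\begin{equation}
\ip{g_i}{\bar z_i-x^\circ}+\tfrac\theta2\|\bar z_i-z_{i-1}\|^2+\bar\Psi_i
\le\theta(r_{i-1}^2-r_i^2)+2\kappa d+d.
\label{eq:inner}
\end{equation}

\noindent\emph{The gradient error.} By Lemma~\ref{lem:free},
$\nabla F(c_i)-g_i=\hX_i-m_{c_i}$. Consider the gauge
$N(v)=\sup_{x,x'\in K_{2a}}\ip{v}{x-x'}$. By~\eqref{eq:size} it is
$6d$-Lipschitz and $\E N(Z)\le4d$. By (F2)--(F4) and
Theorem~\ref{thm:sampler}(c), w.h.p.\
\[ N(\hX_i-m_{c_i})\le4Ld+6d\sqrt{2L}+6d\le L^2d. \]
Applying~\eqref{eq:lower} at $\frac34\mu+\frac14\bar z_i$ gives
$\|\bar z_i-\mu\|_{K_{2a}-\mu}\le4+4\bar\Psi_i/(\kappa d)$. Since $\mu$ and
$x^\circ$ lie in $K_{2a}$,
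\begin{equation}
\ip{\nabla F(c_i)-g_i}{\bar z_i-x^\circ}
\le L^2d\,\bigl(\|\bar z_i-\mu\|_{K_{2a}-\mu}+1\bigr)
\le\kappa d+\tfrac45\bar\Psi_i.
\label{eq:noise}
\end{equation}
So the penalty in~\eqref{eq:inner} pays for the gradient error.

\medskip\noindent\emph{The outer loop.} We have
\[ y_i-c_i=\theta(\bar z_i-z_{i-1})
=(1-\theta)(y_{i-1}-c_i)+\theta(x^\circ-c_i)+\theta(\bar z_i-x^\circ). \]
Smoothness and convexity of $F$ therefore give
\[ F(y_i)\le(1-\theta)F(y_{i-1})+\theta F(x^\circ)
+\theta\Bigl(\ip{\nabla F(c_i)}{\bar z_i-x^\circ}
+\tfrac\theta2\|\bar z_i-z_{i-1}\|^2\Bigr). \]
Let $e_i=F(y_i)-F(x^\circ)+\theta^2r_i^2$. Substituting~\eqref{eq:inner}
and~\eqref{eq:noise}, and using $\theta^2r_{i-1}^2\le4d$, we obtain
\begin{equation}
e_i\le(1-\theta)e_{i-1}+\theta\bigl(4\kappa d-\tfrac15\bar\Psi_i\bigr).
\label{eq:outer}
\end{equation}
By~\eqref{eq:start}, $e_0\le1.1M_0$. Hence
\begin{equation}
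F(y_i)\le0.77M_0+1.1(1-\theta)^iM_0+4\kappa d\le2M_0.
\label{eq:value}
\end{equation}
Both $c_i$ and $c_{i+1}$ are within $2\sqrt d$ of $y_i$. By
Lemma~\ref{lem:free},
$F(c_{i+1})\le2F(y_i)+\|c_{i+1}-y_i\|^2\le M$. So the next call is
admissible. The first call is admissible by~\eqref{eq:start}, which
completes the induction. The final call, at $y_m$, is admissible
by~\eqref{eq:value}.

Since $\theta m\ge10$, \eqref{eq:value} gives $F(y_m)\le0.78M_0$. Let $\hX$
be the final sample. By Lemma~\ref{lem:ext}(a),
Theorem~\ref{thm:sampler}(b) and Lemma~\ref{lem:free},
\[ \beta f(q_b(\hX))\le\phi(\hX)\le\frac{0.78M_0+3d}{0.99}+\frac{9M}{L}
\le0.8M_0=0.8\beta\gamma. \]

\noindent\emph{The cost.} There are $m+1\lesssim R/\sqrt d$ calls to
$\Sample$. Each makes $\lesssim d^2a^2/\gamma^4$ queries of cost at most
$25\gamma$. The inner loops make
$2mn\lesssim d^2/(a\theta)^2\lesssim d^3/a^2$ queries. By
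Lemma~\ref{lem:probe}, the probe for $u_k$ costs at most
$a+a\Psi(u_k)/(\kappa d)$. Sum~\eqref{eq:outer} over $i$, using
$e_i\ge-M_0$ and $\theta m\le11$. This gives
$\sum_i\bar\Psi_i=\mathcal{O}(M_0/\theta)\lesssim md$. Since
$\omega_k\ge1/(2n)$, the inner loops have total cost
$\lesssim mna\lesssim d^3/a$.
\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:main}}

We analyze a run that completes all its epochs. Costs are nonnegative, so
stopping after $T$ queries can only reduce their sum. Each of our
schedules satisfies $4\gamma_\tau\le a_\tau\le4d$ and
$a_\tau/2\le a_{\tau+1}\le a_\tau$ in every epoch that is run. By
induction, Lemmas~\ref{lem:round} and~\ref{lem:descend} show that w.h.p.\
$\Descend$ is always called with a strict frame at level $a_\tau$ and a
point with $f(\bar x)\le\gamma_\tau$. The choice $R=3d$ is valid
by~\eqref{eq:size}. After the last epoch, $f(\bar x)\le\gamma_*$. Since
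$0\le f\le1$, Azuma's inequality shows that w.h.p.\ $R_T$ exceeds the
total cost of the first $T$ queries by at most $\sqrt{2TL}$.

\paragraph{Part (a).} Epoch $\tau$ has cost
$\lesssim d^3/a_\tau+d^{5/2}a_\tau^2/\gamma_\tau^3\lesssim d^{17/6}/\gamma_\tau$.
Summing this geometric series gives
\[ R_T\lesssim d^{17/6}/\gamma_*+T\gamma_*+\sqrt T\lesssim d^{17/12}\sqrt T \]
when $\gamma_*<1$. When $\gamma_*=1$, the claim follows from $R_T\le T$.

\paragraph{Part (b).} Epoch $\tau$ makes
$\lesssim d^3/a_\tau^2+d^{5/2}a_\tau^2/\gamma_\tau^4\lesssim d^{11/4}/\gamma_\tau^2$
queries. The sum is $\lesssim d^{11/4}/\gamma_*^2$.

\paragraph{Part (c).} Halve the observations, so that $0\le f\le1$. For
$T>d^{25/6}$ the claim follows from (a). Otherwise take
$\gamma_*=dT^{-2/5}\in[d^{-2/3},d^{-1/3}]$ and
$a_\tau=4(d\gamma_\tau^3)^{1/2}$. We modify only the arguments passed to
$\Descend$.

Write $a=a_\tau$ and $r=\min\{a,1\}/4$. The ball of radius $r$ around
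$(1-r)\bar x$ lies in $\xset$ and within distance $2r$ of $\bar x$. It is
therefore contained in $K_a$. Set
\[ \tilde\mu=\tfrac12\bigl(\mu+(1-r)\bar x\bigr),\qquad
\tilde H=\bigl(HH^{\mathsf T}+r^2I/d\bigr)^{1/2}. \]
The set $K_a-\tilde\mu$ contains $\frac12(K_a-\mu)$ and the centered ball
of radius $r/2$. Since $(\mu,H)$ is strict,
$\E\|\tilde HZ\|_{K_a-\tilde\mu}\le P/2+2\le P$. By (F2),
$w(\tilde H^{-1}K_a)\le w(H^{-1}K_a)\le d$. So $(\tilde\mu,\tilde H)$ is a
frame, and we may pass it to $\Descend$ with $R=\min\{3d,2\sqrt d/r\}$.
Since $a^2/\gamma_\tau^3=16d$, the epoch now has cost
$\lesssim d^3/\min\{a,1\}\le d^3+d^{5/2}\gamma_\tau^{-3/2}$. Therefore
\[ R_T\lesssim d^3+d^{5/2}\gamma_*^{-3/2}+T\gamma_*+\sqrt T\lesssim dT^{3/5}, \]
where the last step uses $T\ge d^{10/3}$. \qed

\section{Discussion}

For large $T$, the exponent of $d$ in the minimax regret of stochastic
convex bandits is now known to lie in $[4/3,17/12]$. For the number of
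queries needed to find a $\gamma$-minimizer with $\gamma$ small, it lies
in $[5/2,11/4]$. We have not been able to close either gap.

In our analysis both gaps come from the $R/\sqrt d$ outer iterations in
Lemma~\ref{lem:descend}. If every frame had $R\lesssim\sqrt d$, the choices
$a=4d^{1/3}\gamma$ and $a=4d^{1/4}\gamma$ would match the two lower bounds
of~\cite{RH} up to logarithmic factors. Sublevel sets shaped like a
simplex have no such frame, and it is open whether they are really
harder. Our method also relies on $f$ being fixed, since the sampler must
reach equilibrium. The rate $d^{3/2}\sqrt T$ could still be optimal for
adversarial losses.

\begin{thebibliography}{99}

\bibitem{AFHKR} A.~Agarwal, D.~P. Foster, D.~Hsu, S.~M. Kakade and
A.~Rakhlin. Stochastic convex optimization with bandit feedback.
\emph{SIAM J. Optim.}, 23(1):213--240, 2013. arXiv:1107.1744.

\bibitem{AllenZhu} Z.~Allen-Zhu. How to make the gradients small
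stochastically: even faster convex and nonconvex SGD. \emph{NeurIPS}, 2018.

\bibitem{BJLR} A.~Bakhtiari, K.~Jamieson, T.~Lattimore and L.~Ratliff.
Adversarial bandit convex optimization with $d^{3/2}\sqrt n$ regret.
arXiv:2611.33531, 2026.

\bibitem{BLS} A.~Bakhtiari, T.~Lattimore and Cs.~Szepesv\'ari. Thompson
sampling for bandit convex optimisation. \emph{COLT}, 2025.

\bibitem{BLNR} A.~Belloni, T.~Liang, H.~Narayanan and A.~Rakhlin. Escaping
the local minima via simulated annealing: optimization of approximately
convex functions. \emph{COLT}, 2015.

\bibitem{BK} P.~Bizeul and B.~Klartag. Distances between non-symmetric
convex bodies: optimal bounds up to polylog. arXiv:2510.20511.

\bibitem{BEL} S.~Bubeck, R.~Eldan and Y.~T. Lee. Kernel-based methods for
bandit convex optimization. \emph{J. ACM}, 2021. arXiv:1607.03084.

\bibitem{Chaudhari} P.~Chaudhari et al. Entropy-SGD: biasing gradient
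descent into wide valleys. \emph{ICLR}, 2017.

\bibitem{DHK} V.~Dani, T.~P. Hayes and S.~M. Kakade. Stochastic linear
optimization under bandit feedback. \emph{COLT}, 2008.

\bibitem{DNR} A.~Das, D.~Nagaraj and A.~Raj. Utilising the CLT structure in
stochastic gradient based sampling: improved analysis and faster
algorithms. \emph{COLT}, 2023.

\bibitem{dAspremont} A.~d'Aspremont. Smooth optimization with approximate
gradient. \emph{SIAM J. Optim.}, 2008.

\bibitem{EL} R.~Eldan and J.~Lehec. Bounding the norm of a log-concave
vector via thin-shell estimates. In \emph{Geometric Aspects of Functional
Analysis}, Springer, 2014.

\bibitem{FKM} A.~Flaxman, A.~T. Kalai and H.~B. McMahan. Online convex
optimization in the bandit setting: gradient descent without a gradient.
\emph{SODA}, 2005.

\bibitem{FHLM} H.~Fokkema, D.~van der Hoeven, T.~Lattimore and J.~J. Mayo.
Online Newton method for bandit convex optimisation. arXiv:2406.06506, 2024.

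\bibitem{HLPR} N.~Harvey, C.~Liaw, Y.~Plan and S.~Randhawa. Tight analyses
for non-smooth stochastic gradient descent. \emph{COLT}, 2019.

\bibitem{Lan} G.~Lan. Gradient sliding for composite optimization.
\emph{Math. Program.}, 2016.

\bibitem{Lbook} T.~Lattimore. \emph{Bandit Convex Optimisation}.
arXiv:2402.06535.

\bibitem{LG21} T.~Lattimore and A.~Gy\"orgy. Improved regret for
zeroth-order stochastic convex bandits. \emph{COLT}, 2021.

\bibitem{LG23} T.~Lattimore and A.~Gy\"orgy. A second-order method for
stochastic bandit convex optimisation. \emph{COLT}, 2023.

\bibitem{LV} L.~Lov\'asz and S.~Vempala. Fast algorithms for logconcave
functions: sampling, rounding, integration and optimization.
\emph{FOCS}, 2006.

\bibitem{Milman} E.~Milman. On the mean-width of isotropic convex bodies
and their associated $L_p$-centroid bodies. \emph{Int. Math. Res. Not.},
2015.

\bibitem{NY} A.~Nemirovski and D.~Yudin. \emph{Problem Complexity and
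Method Efficiency in Optimization}. Wiley, 1983.

\bibitem{RH} N.~Rajaraman and Y.~Han. The price of hidden curvature:
improved lower bounds for bandit convex optimization. arXiv:2607.18652,
2026.

\bibitem{SZ} O.~Shamir and T.~Zhang. Stochastic gradient descent for
non-smooth optimization: convergence results and optimal averaging
schemes. \emph{ICML}, 2013.

\bibitem{Strassen} V.~Strassen. The existence of probability measures with
given marginals. \emph{Ann. Math. Statist.}, 1965.

\bibitem{Vershynin} R.~Vershynin. \emph{High-Dimensional Probability}.
Cambridge University Press, 2018.

\end{thebibliography}

\appendix
\section{Two auxiliary lemmas}

The first lemma controls every iterate of stochastic gradient descent. It
is a variant of the last-iterate bounds in~\cite{SZ,HLPR} that allows a
small bias and a stopping time.

\begin{lemma}
\label{lem:sgd}
Let $V$ be convex and differentiable, and let $x_{k+1}=x_k-\alpha g_k$ be
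an adapted process. Let $S\le n$ be a stopping time, where $n$ is
moderate. For $k<S$, suppose that $g_k=\nabla V(x_k)+\xi_k+e_k$, where
$\ip{\xi_k}{v}$ is centered and $J\|v\|$-subgaussian given the past, for
every $v$. Suppose also that w.h.p., for all $k<S$,
\[ \|g_k\|\le J,\qquad\|\nabla V(x_{k+1})\|\le J,\qquad\|e_k\|\le J/\sqrt n. \]
Then for each point $y$ fixed at time $0$, w.h.p.\
\[ V(x_k)\le V(y)+\frac{\|x_0-y\|^2}{\alpha k}+\alpha J^2L^3
\qquad\text{for all }1\le k\le S. \]
\end{lemma}

\begin{proof}
Fix $j<k\le n$ and $u\in\{y,x_j\}$. Put $\ell=k-j$, $r_i=\|x_i-u\|$ and
$\bar r=\max_{j\le i\le k}r_i$. Let $\lambda=1/(4\alpha J^2\ell)$. By the
maximal inequality for the exponential supermartingale, with probability
at least $1-e^{-L}$,
\[ -\sum_{i=j}^{k'-1}\ip{\xi_i}{x_i-u}
\le\frac{\lambda J^2}{2}\sum_{i=j}^{k'-1}r_i^2+\frac L\lambda
\qquad\text{for all }j\le k'\le S. \]
We take a union bound over $j$, $k$ and $u$, and from now on let
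$k\le S$. The bias satisfies
$2\alpha\sum_{i=j}^{k-1}\|e_i\|r_i\le\frac14\bar r^2+4\alpha^2J^2\ell$.
Expanding $r_{i+1}^2$ and using convexity, we get for $j\le k'\le k$
\[ r_{k'}^2+2\alpha\sum_{i=j}^{k'-1}\bigl(V(x_i)-V(u)\bigr)
\le r_j^2+\tfrac12\bar r^2+13\alpha^2J^2L\ell. \]
Suppose that $V(x_i)\ge V(u)$ for all $j\le i\le k$. Maximizing over $k'$
then gives $\frac12\bar r^2\le r_j^2+13\alpha^2J^2L\ell$. We also have
$2\alpha(V(x_k)-V(u))\le2\alpha Jr_k\le r_k^2+\alpha^2J^2$. Hence
\begin{equation}
\sum_{i=j}^k\bigl(V(x_i)-V(u)\bigr)\le\frac{r_j^2}{\alpha}+\Theta\ell,
\qquad\text{where }\Theta=14\alpha J^2L.
\label{eq:window}
\end{equation}

Take $j=0$ and $u=y$. Either some $i\le k$ has $V(x_i)<V(y)$,
or~\eqref{eq:window} applies. In both cases some $i\le k$ satisfies
$V(x_i)\le V(y)+\|x_0-y\|^2/(\alpha k)+\Theta$. Given such an $i$, let $j$
minimize $V(x_j)$ over $i\le j\le k$. If $j<k$, apply~\eqref{eq:window}
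with $u=x_j$. More than $\ell/2$ indices lie in $[j+\ell/2,k]$, so one of
them, say $i'$, has $V(x_{i'})\le V(x_j)+2\Theta$. Passing from $i$ to $i'$
at least halves the distance to $k$ and raises $V$ by at most $2\Theta$.
We reach $k$ after at most $1+\log_2n\le L$ repetitions, and
$(2L+1)\Theta\le\alpha J^2L^3$.
\end{proof}

The second lemma transfers the comparison (F4) from a log-concave vector
to the gradient of its potential.

\begin{lemma}
\label{lem:dual}
Let $X$ have density proportional to $e^{-V}$ and covariance $\Sigma$,
where $V$ is convex and has a Lipschitz gradient. For every gauge $N$,
\[ \E N(\Sigma^{-1/2}Z)\le4L\,\E N(\nabla V(X)). \]
\end{lemma}

\begin{proof}
Replace $X$ by $\Sigma^{-1/2}(X-\E X)$ and $N$ by $N\circ\Sigma^{-1/2}$.
Neither side changes, so we may assume that $\E X=0$ and $\Sigma=I$. Let
$U$ be the stationary solution of $dU_t=-\nabla V(U_t)\,dt+\sqrt2\,dW_t$.
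Then
\[ \sqrt2\,W_t=U_t-U_0+\int_0^t\nabla V(U_r)\,dr. \]
Apply $N$, take expectations, and use (F4) for $U_t$ and for $-U_0$. This
gives
\[ \sqrt{2t}\,\E N(Z)\le2L\,\E N(Z)+t\,\E N(\nabla V(X)). \]
The choice $t=8L^2$ proves the claim.
\end{proof}

\end{document}
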